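\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{notation}[prop]{Notation}
\newtheorem{remark}[prop]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\del}{\partial}
\newcommand{\hV}{\widehat V}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\crit}{Crit}
\DeclareMathOperator{\dist}{dist}

\title{Exotic four-manifolds are nearby Lagrangians}
\author{Claude}
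\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed, simply connected, smooth 4-manifold. We show that every smooth manifold homeomorphic to $X$ embeds in $T^*X$ as an exact Lagrangian, joined to the zero section by an exact Lagrangian cobordism. So a nearby Lagrangian need not be diffeomorphic to the base, and Arnold's nearby Lagrangian conjecture fails in dimension four, for instance over a K3 surface. The same construction gives, for each $n\geq4$, an exact Lagrangian cobordism between two closed $n$-manifolds with different fundamental groups. This disproves a conjecture of Biran and Cornea. The construction places two sheets of a single Lagrangian in a position resembling the one in which Tanaka pairs a test object with a cobordism.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a closed, connected, smooth manifold $X$. A {\em nearby Lagrangian} is a closed, connected, exact Lagrangian submanifold $L\subset T^*X$. How closely must $L$ resemble the zero section? Here are three possible answers, in increasing order of strength.
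\begin{enumerate}
\item {\em $L$ is homotopy equivalent to $X$.} This is a theorem of Abouzaid and Kragh~\cite{abouzaid-nearby,kragh}. The equivalence is even simple~\cite{abouzaid-kragh}.

\item {\em $L$ is diffeomorphic to $X$.} This is the weak form of Arnold's nearby Lagrangian conjecture; see the introduction of~\cite{eks}. The evidence for it begins with Abouzaid's theorem that an exotic $(4k+1)$-sphere bounding no parallelizable manifold has no Lagrangian embedding in $T^*S^{4k+1}$~\cite{abouzaid-spheres}. For general $X$, the normal invariant of $L\to X$ is 2-torsion~\cite{aack}.

\item {\em $L$ is Hamiltonian isotopic to the zero section.} This is the conjecture itself. A recent preprint of OpenAI~\cite{openai} gives a counterexample with $X=S^9\times S^{N-1}$, for some large even $N$. The Lagrangian constructed there is diffeomorphic to $X$, so it leaves the weak form open.
\end{enumerate}

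There is a parallel question for cobordisms. A compact exact cobordism of branes induces an equivalence between its ends in the Fukaya category, by work of Tanaka~\cite{tanaka} and of Biran and Cornea~\cite{biran-cornea}. The basic example is the suspension of a Hamiltonian isotopy. In 2012 Biran and Cornea conjectured that every exact Lagrangian cobordism between two closed Lagrangians is Hamiltonian isotopic to a suspension; the conjecture is recorded in~\cite{suarez}.

This paper disproves both the weak nearby Lagrangian conjecture and the Biran--Cornea conjecture, by a single construction.

\subsection{Main results}

\begin{theorem}\label{theorem.nearby}
Let $X$ be a closed, simply connected, smooth 4-manifold. A closed, connected, smooth 4-manifold $X'$ admits an exact Lagrangian embedding into $T^*X$ if and only if $X'$ is homeomorphic to $X$.
\end{theorem}

The ``only if'' direction follows from known results. The content is the construction of the embedding, which comes with a cobordism.

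\begin{theorem}\label{theorem.h-cobordism}
In Theorem~\ref{theorem.nearby}, the embedding can be chosen so that there is an exact Lagrangian cobordism in $T^*X\times T^*\RR$ from the zero section to $X'$. This cobordism is an h-cobordism.
\end{theorem}

Here are some consequences.

\begin{corollary}\label{cor.examples}
\leavevmode
\begin{enumerate}
\item The cotangent bundle of a K3 surface contains infinitely many pairwise non-diffeomorphic nearby Lagrangians.
\item Every homotopy 4-sphere is a nearby Lagrangian in $T^*S^4$. In particular, the weak nearby Lagrangian conjecture for $S^4$ is equivalent to the smooth 4-dimensional Poincar\'e conjecture.
\item Whether a closed, simply connected, smooth 4-manifold has a Lagrangian embedding in a given symplectic 8-manifold depends only on its homeomorphism type.
\end{enumerate}
\end{corollary}

Outside cotangent bundles, the construction can also change the homotopy type. Write $\TT^k$ for the $k$-torus.

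\begin{theorem}\label{theorem.pi1}
There is a homology 3-sphere $\Sigma$ with $\pi_1\Sigma\neq1$ such that the following holds. For every $n\geq4$, there are a Weinstein manifold $M$ of dimension $2n$ and an exact Lagrangian cobordism $W\subset M\times T^*\RR$ with ends
\[
L\cong\Sigma\times\TT^{n-3}
\qquad\text{and}\qquad
L'\cong S^3\times\TT^{n-3}.
\]
Moreover $c_1(M)=0$, and $W$ is graded and spin.
\end{theorem}

Applying \cite[Corollary~1.3]{tanaka}, which says that a compact cobordism between compact branes induces an equivalence in the Fukaya category, we conclude:

\begin{corollary}
In every dimension $n\geq4$, there are closed exact branes which are equivalent in the $\ZZ$-graded Fukaya category over $\ZZ$, but which have non-isomorphic fundamental groups.
\end{corollary}

\subsection{Relation to other works, and open questions}

\begin{remark}[Rigidity of exact cobordisms]
Su\'arez~\cite{suarez} proved that an orientable, spin, exact Lagrangian cobordism $W$ is diffeomorphic to a product, provided that $\dim W>5$ and that both ends include into $W$ by isomorphisms on $\pi_1$. See also~\cite{tanaka-h,barraud-suarez}. Theorem~\ref{theorem.h-cobordism}, with $X$ a K3 surface, shows that the hypothesis on dimension cannot be dropped. Theorem~\ref{theorem.pi1} shows the same for the hypothesis on $\pi_1$.
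\end{remark}

\begin{remark}[Sources of the ideas]
A resemblance to the pairing of~\cite{tanaka} is discussed in Section~\ref{section.overview}. We use three ideas from the literature.
\begin{enumerate}
\item (Corks.) The topological input is the cork theorem of Curtis, Freedman, Hsiang and Stong~\cite{cfhs} and of Matveyev~\cite{matveyev}. We need Matveyev's refinement that the twisted double of the cork can be taken to be $S^4$.
\item (Stable Morse theory.) Laudenbach~\cite{laudenbach} and Eliashberg and Gromov~\cite{eliashberg-gromov} found that disjoining the graph of $df$ from the zero section is governed by the stable Morse theory of $f$, which is more flexible than its ordinary Morse theory. Proposition~\ref{prop.disjunction} is an instance of their principle, and we claim no novelty for its statement. We give a direct proof by general position.
\item (Ambient surgery.) Before its double points are removed, our cobordism is a form of iterated Legendrian ambient surgery~\cite{rizell}, or of Lagrangian antisurgery~\cite{haug}. Doubles of Lagrangians with boundary also appear in~\cite{courte-ekholm}.
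\end{enumerate}
\end{remark}

\begin{remark}[What is not proved]
Knapp~\cite{knapp} showed that homeomorphic orientable {\em open} 4-manifolds have symplectomorphic cotangent bundles. For closed, simply connected, homeomorphic $X$ and $X'$, Theorem~\ref{theorem.nearby} shows that every compact subset of either cotangent bundle embeds symplectically in the other. We do not know whether $T^*X$ and $T^*X'$ are symplectomorphic. We also do not address the weak nearby Lagrangian conjecture in dimensions other than four.
\end{remark}

\section{Overview of the proof}\label{section.overview}

\begin{remark}[Prerequisites]
The construction uses handle theory at the level of~\cite{milnor}, Weinstein's neighborhood theorem, and two results which we state in full: the cork theorem (Theorem~\ref{theorem.cork}) and the Gromov--Lees theorem (Theorem~\ref{theorem.gromov-lees}). It uses no holomorphic curves.
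\end{remark}

\begin{notation}
Following~\cite{tanaka}, we write $F=\RR$ for the direction in which cobordisms propagate. The coordinates on $T^*F$ are $(t,\tau)$. A {\em Lagrangian cobordism} from $L$ to $L'$ is an embedded Lagrangian $W\subset M\times T^*F$ which equals $L\times F$ for $t\leq t_0$, equals $L'\times F$ for $t\geq t_1$, and is compact over $[t_0,t_1]$.

We write $\Gamma_u$ for the graph of $du$ in a cotangent bundle, and $O$ for the zero section. Our signs are $\omega=dp\wedge dq$ and $\iota_{X_G}\omega=-dG$. Thus the Hamiltonian $-u$, pulled back from the base, generates fiberwise translation by $du$.
\end{notation}

By the cork theorem, $X'$ is obtained from $X$ by regluing a contractible piece $C$ along its boundary $\Sigma$. Let $V$ be $C$ with a ball removed. Equivalently, $X'$ is obtained by cutting $X$ along $\Sigma$ and inserting two copies of $V$, joined along $S^3$. We carry out this insertion inside $T^*X$ in three steps.
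\begin{enumerate}
\item We attach to the zero section, along $\Sigma$, an embedded Lagrangian copy of $V$. We call it the {\em wing} (Section~\ref{section.geometry}).
\item We push the zero section along the wing, like a finger (Section~\ref{section.finger}). The finger has two sheets $\Gamma_{\pm\epsilon f}\subset T^*V$, where $f$ is a Morse function on $V$. This gives an immersion of $X'$ whose double points are the critical points of $f$.
\item We move one sheet off the other. This cannot be done by changing $f$, since $V$ is not a product. It can be done by a Hamiltonian isotopy (Section~\ref{section.disjunction}).
\end{enumerate}

\subsection{The pairing}

Steps 2 and 3 must be combined into one embedded cobordism, and our configuration for this resembles the one behind the pairing of~\cite[Section~2.1]{tanaka}. There, a cobordism $E$ from $E_0$ to $E_1$ is paired with $A\times\gamma$, where $A$ is a test Lagrangian and the curve $\gamma\subset T^*F$ tunnels beneath $E$ in the $\tau$ coordinate. Whatever $E$ does between its ends, the only intersections are
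\begin{equation}\label{eqn.ends}
(A\cap E_0)\ \sqcup\ (A\cap E_1).
\end{equation}

In this comparison, one sheet of the finger is the test object $A\times\gamma$. The other sheet is the cobordism $E$, namely the suspension of the isotopy in Step 3. The second set in (\ref{eqn.ends}) is then empty. At the incoming end the two sheets are joined along a fold, and the points of the first set become the handles of $W$. No double points remain.

\subsection{The disjunction}

The critical points of $f$, and the gradient lines between them, form a graph. Near this graph, $f$ agrees with a function $g$ whose critical points do cancel. The cancellation takes place near a 2-complex $\Delta$ attached to a neighborhood of the graph. Since $2+1<4$, we can deform $f$ to $g$ along $\Delta$ without creating critical points.

The corresponding Hamiltonian isotopy may drag other parts of $\Gamma_f$ over $\Delta$. However, the cancellation for $g$ can be confined, away from the graph, to a small neighborhood of a 3-dimensional subset of $T^*V$. Since $3+4<8$, the other parts can be kept out of the way.

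\section{Topological preliminaries}\label{section.topology}

\subsection{Corks}

\begin{defn}
A compact contractible 4-manifold $C$ is {\em AC} (for Andrews--Curtis) if it has a handle decomposition with one 0-handle, $m$ 1-handles and $m$ 2-handles, with the following property. If $x_1,\ldots,x_m$ are the free generators given by the 1-handles, then the $j$th attaching circle represents the conjugacy class of $x_j$.
\end{defn}

This is the terminology of~\cite[Section~1]{melvin-schwartz}. The double of an AC manifold is $S^4$: homotopic curves in a 4-manifold are isotopic, so the handles of $C\times[0,1]$ cancel.

\begin{example}\label{example.mazur}
Mazur's manifold~\cite{mazur} has one 1-handle, and one 2-handle which runs algebraically once over it. So it is AC. Its boundary is not simply connected.
\end{example}

\begin{theorem}[\cite{cfhs,matveyev}]\label{theorem.cork}
Let $X$ and $X'$ be homeomorphic, closed, simply connected, smooth 4-manifolds. There are an AC manifold $C\subset X$ and an involution $\sigma$ of $\del C$ such that
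\[
(X\setminus\interior C)\cup_\sigma C\cong X'
\qquad\text{and}\qquad
C\cup_\sigma(-C)\cong S^4.
\]
\end{theorem}

In this form, the result is the Relative Involutory Cork Theorem of~\cite[Section~1]{melvin-schwartz}, applied after removing a ball from each manifold. There, such a cork is called {\em simple}.

\subsection{The Morse function}\label{section.morse}

Fix an oriented AC manifold $C$. After adding a cancelling pair of handles if necessary, we have $m\geq1$. Let $\Sigma=\del C$, a homology sphere, and let $V$ be $C$ minus the interior of its 0-handle. Then $V$ is simply connected and $H_*(V,S^3)=0$. So $V$ has a unique spin structure, and by duality
\begin{equation}\label{eqn.acyclic}
H^*(V,\Sigma;A)=0\qquad\text{for every abelian group $A$.}
\end{equation}

Let $\hV$ be obtained from $V$ by attaching an infinite collar to each end. Turning the handle decomposition upside down gives a proper Morse function
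\[
f:\hV\to\RR,\qquad V=f^{-1}[-1,1],\qquad f^{-1}(-1)=\Sigma,\qquad f^{-1}(1)=S^3.
\]
It has $m$ critical points of index 2 at level $-1/2$, $m$ critical points of index 3 at level $1/2$, and no others.

\begin{lemma}[The trivial model]\label{lemma.model}
There are compact 4-manifolds with corners $B_0\subset B\subset\hV$, and a function $g$ defined near $B$ with $g(B)=[-1,1]$, satisfying the following.
\begin{enumerate}
\item The critical points of $f$ lie in the interior of $B_0$, and $g=f$ near $B_0$.
\item There is a compact connected 3-manifold $H$, with boundary $\del_0H\sqcup\del_1H$ and $\del_1H\cong S^2$, such that
\[
B=B_0\cup_{\del_0H\times[-1,1]}\big(H\times[-1,1]\big).
\]
On $H\times[-1,1]$, the function $g$ is the second coordinate. The boundary of $B$ consists of the two levels $g=\pm1$ and of $\del_1H\times[-1,1]$.
\item There is a function $g^0:B\to[-1,1]$ without critical points which agrees with $g$ near $\del B$.
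\end{enumerate}
\end{lemma}

The proof is handle theory, and is given in the appendix.

\section{Geometric setup}\label{section.geometry}

\subsection{The disjoining isotopy}

The following is proved in Section~\ref{section.disjunction}.

\begin{prop}\label{prop.disjunction}
There is a compactly supported Hamiltonian isotopy of $T^*\hV$ which carries $\Gamma_f$ off the zero section.
\end{prop}

Since fiberwise scaling is conformally symplectic, the proposition remains true when $f$ is composed with an increasing affine map of $\RR$. The projection to $\hV$ of the support of the isotopy does not change.

\begin{notation}\label{notation.rescale}
In this section and the next, we use this freedom to renormalize $f$, so that its critical points and the projection of the support lie in $f^{-1}(1,2)$. We identify
\[
V=f^{-1}[0,3],\qquad f^{-1}(-\infty,1]=\Sigma\times(-\infty,1].
\]
On the latter set $f$ is the second coordinate $r$, and we write $p_r$ for the dual coordinate. We also fix a Riemannian metric on $\hV$.
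\end{notation}

The map $(x,p)\mapsto(x,df(x)-2p)$ multiplies $\omega$ by $-2$. It takes $O$ to $\Gamma_f$ and $\Gamma_f$ to $\Gamma_{-f}$. Conjugating by it and reparametrizing time, we obtain a Hamiltonian $G_t$ whose flow $\psi_t$ satisfies
\begin{equation}\label{eqn.psi}
\psi_t=\mathrm{id}\ \text{ for }t\leq1,
\qquad
\psi_t(\Gamma_{-f})\cap\Gamma_f=\emptyset\ \text{ for }t\geq2.
\end{equation}
The function $G$ has compact support in $T^*\big(f^{-1}(1,2)\big)\times\{1<t<2\}$.

\subsection{The wing}

We use the relative h-principle for Legendrian immersions in a contactization, in the following form. See~\cite{gromov,lees} and \cite[Chapter~16]{eliashberg-mishachev}.

\begin{theorem}[Gromov, Lees]\label{theorem.gromov-lees}
Let $M$ be an exact symplectic $2n$-manifold, $Z$ a compact $n$-manifold, and $A\subset Z$ a closed collar of a boundary component. Let $\iota:Z\to M$ be a map covered by a complex bundle isomorphism $TZ\otimes\CC\to\iota^*TM$. Suppose that near $A$ the map $\iota$ is an exact Lagrangian immersion, and the isomorphism is its complexified differential. Then there is an exact Lagrangian immersion $Z\to M$ which agrees with $\iota$ near $A$.
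\end{theorem}

Let $\Pi\subset T^*\hV$ be the Lagrangian
\[
\Pi=\Sigma\times\{r=-p_r^2\}\subset T^*\Sigma\times T^*(-\infty,1].
\]
It is the product of the zero section of $T^*\Sigma$ with a parabola.

\begin{lemma}\label{lemma.wing}
Let $M$ be an exact symplectic 8-manifold and $L\subset M$ a closed Lagrangian. Let $\Sigma\hookrightarrow L$ be an embedding such that $\pi_1\Sigma\to\pi_1M$ is trivial. Then for some $0<a<1$ there is a symplectic embedding
\[
\Phi:\cN:=\{(x,p)\in T^*\hV\ :\ -a<f(x)<3,\ |p|<a\}\longrightarrow M
\]
with $\Phi^{-1}(L)=\Pi\cap\cN$, which restricts to the given embedding on $\Sigma\times\{0\}$.
\end{lemma}

\begin{proof}
Since $H^1(\Sigma;\ZZ/2)=0$, the hypersurface $\Sigma$ is two-sided in $L$. Weinstein's theorem identifies a neighborhood of $\Sigma$ in $M$ with a neighborhood of $\Sigma$ in $T^*\Sigma\times T^*\RR$, in such a way that $L=\Sigma\times\{p_s=0\}$. Here $(s,p_s)$ are the coordinates of $T^*\RR$. In the symplectic coordinates
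\[
r=-p_s-s^2,\qquad p_r=s,
\]
the Lagrangian $L$ becomes $\Pi$. For small $b>0$, the set $\Sigma\times\{p_r=0,\ |r|\leq2b\}$ gives a Lagrangian embedding $\iota$ of $A=f^{-1}[-2b,2b]$. It meets $L$ only along $\Sigma\times\{0\}$, and it is exact because $H^1(\Sigma;\RR)=0$.

We extend $\iota$ to $Z=f^{-1}[-2b,3]$. Up to homotopy, $Z$ is obtained from $A$ by attaching cells of dimensions 2 and 3. The map extends continuously over the 2-cells by the hypothesis on $\pi_1$. The remaining obstruction lies in $H^3(V,\Sigma;\pi_2M)$. The obstructions to extending the complexified differential lie in $H^{i+1}(V,\Sigma;\pi_iU(4))$. All the coefficients are constant because $V$ is simply connected, so these groups vanish by (\ref{eqn.acyclic}). By Theorem~\ref{theorem.gromov-lees}, $\iota$ extends to a Lagrangian immersion of $Z$.

Make a generic small exact perturbation supported in $\{f>b\}$. The immersion is still an embedding on $A$. It now has finitely many double points, and away from $\Sigma\times\{0\}$ it meets $L$ in finitely many points. Call a point of $\{f>b\}$ {\em bad} if it maps to a double point or to $L$. Join the bad points to the boundary sphere $f^{-1}(3)$ by disjoint arcs in $\{f>b\}$, and push this sphere inward along the arcs. This gives an embedding $Z\to Z$ which is the identity on $\{f\leq b\}$, and whose image has no bad points. Precomposing with it, we obtain a Lagrangian embedding of $Z$ which meets $L$ only along $\Sigma\times\{0\}$.

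By the relative form of Weinstein's theorem, our chart near $\Sigma$ extends to a symplectic embedding of a neighborhood of the zero section of $T^*Z$. By compactness, its restriction to $\cN$ has the required properties for $a$ small.
\end{proof}

\section{The finger construction}\label{section.finger}

\begin{theorem}\label{theorem.finger}
Let $M$, $L$ and $\Sigma\hookrightarrow L$ be as in Lemma~\ref{lemma.wing}. There is a Lagrangian cobordism $W$ from $L$ to a closed embedded Lagrangian $L'$ such that:
\begin{enumerate}
\item $L'$ is diffeomorphic to the manifold obtained by cutting $L$ along $\Sigma$ and inserting $V\cup_{S^3}V$. Each copy of $\Sigma\subset\del V$ is glued to one side of the cut by the given embedding.
\item $W$ is homotopy equivalent, relative to $L$, to $L\cup_\Sigma V$.
\end{enumerate}
In particular, $H^*(W;A)\to H^*(L;A)$ is an isomorphism for every abelian group $A$. If $L$ is exact, so are $W$ and $L'$.
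\end{theorem}

The rest of this section proves the theorem, assuming Proposition~\ref{prop.disjunction}.

\subsection{Choices}

Fix $G$ and $\psi$ as in (\ref{eqn.psi}), and fix $\Phi$ and $a$ as in Lemma~\ref{lemma.wing}. We make the following choices, in order.
\begin{enumerate}
\item A smooth function $c:F\to[3,\infty)$, constant on each side of $[0,3]$, with $c'>0$ on $(0,3)$ and
\begin{equation}\label{eqn.depth}
c'(t)>\max|G|\qquad\text{for }1\leq t\leq2.
\end{equation}
This sets the depth of the tunnel.
\item A smooth function $\chi:F\to[0,1]$ with $\chi=0$ for $t\leq0$, $\chi=1$ for $t\geq1$, and $\chi'>0$ on $(0,1)$.
\item A number $\delta>0$ such that $2\delta<a$, and $\sqrt{2\delta}\,|df|<a$ on $f^{-1}[-a,3]$.
\item A small number $\epsilon>0$ and a smooth function $k_1(r,t)$, depending on $t$ only through $c(t)$, such that $-1\leq\del_rk_1<0$, $k_1(3,t)<0$, and
\[
k_1(r,t)=
\begin{cases}
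-r& r\leq-\delta,\\
\big(\tfrac32\epsilon\,(c(t)-r)\big)^{2/3}&1\leq r\leq2.
\end{cases}
\]
\end{enumerate}
To see that $k_1$ exists, note that for small $\epsilon$ the second formula has values in $(0,\delta)$ and $r$-derivative in $(-1,0)$. So for each value of $c$, one can extend it by prescribing $\del_rk_1$ on the remaining intervals. The conditions are convex, so the extensions can be patched smoothly in $c$.

Let $\psi^\epsilon_t$ be the conjugate of $\psi_t$ by the scaling $p\mapsto\epsilon p$. It is generated by $G^\epsilon_t(x,p)=\epsilon G_t(x,p/\epsilon)$. We also take $\epsilon$ small enough that $G^\epsilon_t$ is supported in $\cN$.

Finally, set
\[
k(r,t)=-(1-\chi(t))\,r+\chi(t)\,k_1(r,t),
\qquad
h(x,t)=k(f(x),t).
\]
Then $-1\leq\del_rk<0$ and $k(3,t)<0$. We have $k=-r$ when $t\leq0$ or $r\leq-\delta$, and $k$ is independent of $t$ for $t\geq3$. Also
\begin{equation}\label{eqn.dtk}
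\del_tk=\chi'\cdot(k_1+r)+\chi\,\del_tk_1>0
\qquad\text{for }1\leq r\leq2,\ 0<t<3.
\end{equation}

\subsection{The immersed finger}

Define
\[
P=\{(x,t,\eta)\in\hV\times F\times\RR\ :\ \eta^2=h(x,t),\ f(x)\geq-2\delta\}
\]
and
\[
j:P\to T^*(\hV\times F),\qquad j(x,t,\eta)=\big(x,t,\ \eta\,dh(x,t)\big).
\]

\begin{lemma}\label{lemma.immersed}
$P$ is a smooth manifold with boundary, and $j$ is a proper Lagrangian immersion with image in $\cN\times T^*F$. Its double points lie over $\crit(f)\times[3,\infty)$. Where $t\leq0$ or $f\leq-\delta$, its image agrees with $\Pi\times F$.
\end{lemma}

\begin{proof}
Suppose that $h\geq0$ and $dh=0$ at $(x,t)$. Since $\del_rk<0$, the point $x$ is critical for $f$, so $1<f(x)<2$. Then $h\geq0$ forces $t>0$, and (\ref{eqn.dtk}) forces $t\geq3$. At such a point $h>0$.

So $0$ is a regular value of $h$, and $P$ is smooth. Where $\eta\neq0$, the image of $j$ is locally a graph over $\hV\times F$. Where $dh\neq0$, one recovers $\eta$ smoothly from $\eta\,dh$. Hence $j$ is an immersion, with double points only where claimed. The canonical 1-form pulls back to $\eta\,dh=2\eta^2d\eta$, which is closed, so $j$ is Lagrangian.

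On $P$ we have $f<3$ and $\eta^2\leq2\delta$. So the $T^*\hV$ component of $\eta\,dh$ has norm at most $\sqrt{2\delta}\,|df|<a$. Finally, where $k=-r$ we have $r=-\eta^2$, $p_r=-\eta$ and $\tau=0$, which describes $\Pi\times F$.
\end{proof}

Remove from $L\times F$ the part $\Phi(\Pi\cap\{r\geq-2\delta\})\times F$, and replace it by $(\Phi\times\mathrm{id})(j(P))$. By Lemmas~\ref{lemma.wing} and~\ref{lemma.immersed}, the result is an immersed Lagrangian cobordism starting at $L$. Its only double points are those of $j$.

\subsection{Removing the double points}

Consider the region $f^{-1}(1,2)\times[1,\infty)\subset\hV\times F$. There $h>0$, and
\[
\sqrt h\,dh=d\big(\tfrac23h^{3/2}\big)=\epsilon\,(c'dt-df).
\]
So over this region $j(P)$ consists of the two sheets
\[
\Gamma_{-\epsilon f}\times\gamma_+
\qquad\text{and}\qquad
\Gamma_{\epsilon f}\times\gamma_-,
\qquad\text{where }\gamma_\pm=\{\tau=\pm\epsilon c'(t)\}.
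\]
The second sheet corresponds to the test object of Section~\ref{section.overview}, and we leave it alone. To the first we apply the symplectomorphism
\[
\Psi(z,t,\tau)=\big(\psi^\epsilon_t(z),\ t,\ \tau-G^\epsilon_t(\psi^\epsilon_t(z))\big)
\]
of $T^*\hV\times T^*F$. This map preserves the part of $\cN\times T^*F$ over our region, and it is the identity over a neighborhood of the frontier of the region. So the result is again an immersed Lagrangian, which we call $W$.

\begin{lemma}
$W$ is an embedded Lagrangian cobordism.
\end{lemma}

\begin{proof}
Each of the two sheets is embedded, and no other part of $W$ lies over the region. So it suffices to show that they are disjoint.

For $1\leq t\leq2$, the moved sheet has $\tau\geq\epsilon(c'-\max|G|)>0$ by (\ref{eqn.depth}), while the other sheet has $\tau<0$. For $t\geq2$, the two sheets project into the subsets $\psi_2^\epsilon(\Gamma_{-\epsilon f})$ and $\Gamma_{\epsilon f}$ of $T^*\hV$. These are disjoint by (\ref{eqn.psi}).

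For $t\geq3$, all the data are independent of $t$ and $\tau=0$. So there $W=L'\times F$ for a closed embedded Lagrangian $L'$.
\end{proof}

\subsection{The topology of the cobordism}

\begin{proof}[Proof of Theorem~\ref{theorem.finger}]
The map $\Psi$ preserves $t$. So as an abstract manifold with a function $t$, the cobordism $W$ is still the union of $P$ with the remaining part of $L\times F$.

Let $r_0(t)$ be the unique zero of $k(\cdot,t)$. Then $2<r_0(3)<3$. The level $t=3$ of $P$ is the double of $f^{-1}[-2\delta,r_0(3)]\cong V$ along $f^{-1}(r_0(3))\cong S^3$. It replaces a two-sided collar of $\Sigma$ in $L$. This proves the first assertion.

For the second, restrict to $0\leq t\leq3$, and consider the fold
\[
P_0=\{\eta=0\}=\{(x,t):f(x)=r_0(t)\}.
\]
By (\ref{eqn.dtk}), $r_0'>0$ whenever $1\leq r_0\leq2$. So $r_0$ crosses $[1,2]$ exactly once, and $P_0$ is $f^{-1}[1,2]$ with a collar at each end. That is, $P_0\cong V$, and $P_0$ meets $L$ in $\Sigma$.

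A point of $W$ is critical for $t$ exactly when it lies in $P$, $\eta=0$, and $df=0$. At such a point the Hessian of $t$ is
\[
\frac{1}{\del_tk}\Big(2\,d\eta^2-\del_rk\cdot\mathrm{Hess}f\Big).
\]
This is nondegenerate, and positive in the direction normal to $P_0$. Choose a gradient-like vector field for $t$ which is tangent to $P_0$. Its descending disks then lie in $P_0$. Both $W$ and $L\cup P_0$ deformation retract onto the union of $L$ with these disks. Hence the inclusion $L\cup_\Sigma V\to W$ is a homotopy equivalence.

The statement on cohomology now follows from (\ref{eqn.acyclic}). If $\theta$ is the primitive of the symplectic form of $M$, the class of $\theta+\tau\,dt$ in $H^1(W;\RR)$ restricts to the class of $\theta|_L$. So it vanishes when $L$ is exact.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{theorem.nearby} and~\ref{theorem.h-cobordism}]
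A nearby Lagrangian is homotopy equivalent to $X$~\cite{abouzaid-nearby,kragh}. Homotopy equivalent, closed, simply connected, smooth 4-manifolds are homeomorphic~\cite{freedman}. This proves the ``only if'' direction.

Conversely, let $X'$ be homeomorphic to $X$, and take $C\subset X$ and $\sigma$ from Theorem~\ref{theorem.cork}. Apply Theorem~\ref{theorem.finger} with $M=T^*X$, with $L$ the zero section, and with the {\em twisted} embedding
\[
\Sigma\xrightarrow{\ \sigma\ }\del C\subset X.
\]
The hypothesis on $\pi_1$ holds because $M$ is simply connected. We obtain an exact cobordism $W$ from the zero section to an exact Lagrangian
\[
L'\cong\Big((X\setminus\interior C)\cup_\sigma V\Big)\ \cup_{S^3}\ \Big(V\cup_\sigma C\Big).
\]
By Theorem~\ref{theorem.cork}, the first piece is $X'$ minus a ball. The second is $S^4$ minus a ball, hence is a ball. Every diffeomorphism of $S^3$ extends over the ball~\cite{cerf}, so $L'\cong X'$.

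Finally, $W\simeq X\cup_\Sigma V$ is simply connected, and so are both of its ends. We have $H_*(W,X)=0$, and $H_*(W,X')=0$ by duality. So $W$ is an h-cobordism.
\end{proof}

\begin{remark}
The fundamental group of $\del C$ always dies in $C$. So the same argument embeds in $T^*X$ the twist of $X$ along any cork $(C,\sigma)$ with $C$ an AC manifold and $C\cup_\sigma(-C)\cong S^4$, whether or not $X$ is simply connected.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor.examples}]
A K3 surface has infinitely many smooth structures~\cite{fintushel-stern}, and every homotopy 4-sphere is homeomorphic to $S^4$~\cite{freedman}. This gives the first two assertions. For the third, scale $X'\subset T^*X$ into a Weinstein neighborhood of a given Lagrangian copy of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem.pi1}]
Let $C$ be Mazur's manifold (Example~\ref{example.mazur}) and $\Sigma=\del C$. Choose disjoint isotropic circles in the unit cotangent bundle of $\Sigma$ which represent generators of $\pi_1\Sigma$. Attach Weinstein 2-handles~\cite{weinstein} to the disk cotangent bundle along them, and complete. The result is a simply connected Weinstein 6-manifold $M_0$ which contains $\Sigma$ as an exact Lagrangian.

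The symplectic normal bundle of each circle has complex rank one, and twisting its framing once changes the relative Chern number of the handle by one. So we can choose the framings so that the canonical trivialization of $\det_\CC T(T^*\Sigma)$ extends over $M_0$. Then $c_1(M_0)=0$, and $\Sigma$ has vanishing Maslov class.

Apply Theorem~\ref{theorem.finger} to $L=\Sigma\times S^1\subset M_0\times T^*S^1$ and the hypersurface $\Sigma\times\{\mathrm{pt}\}$. Cutting $L$ gives $\Sigma\times[0,1]$, so $L'$ is the double of $V$ along its whole boundary. The double of $C$ is $S^4$, so $V\cup_\Sigma V\cong S^3\times[0,1]$. Hence $L'$ is an orientable $S^3$-bundle over the circle, and so $L'\cong S^3\times S^1$ by~\cite{cerf}.

The cobordism $W$ is exact. Since $L\to W$ is an isomorphism on cohomology with any constant coefficients, the grading, orientation and spin structure of $L$ extend over $W$. This settles the case $n=4$. For $n>4$, take the product with the zero section of $T^*\TT^{n-4}$.
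\end{proof}

\section{Proof of the disjunction}\label{section.disjunction}

We now prove Proposition~\ref{prop.disjunction}. We return to the normalization of $f$ from Section~\ref{section.morse}, and take $B_0$, $B$, $H$, $g$ and $g^0$ from Lemma~\ref{lemma.model}.

Identify $H$ with $H\times\{0\}\subset B$. Since $H$ is connected, we can collapse it from its boundary component $\del_1H$ onto a finite 2-complex $\Delta$ with smooth simplices. This complex contains $\del_0H$ and misses $\del_1H$. Moreover, $H$ embeds in any neighborhood of $\Delta$ in $H$, by an embedding which is the identity near $\del_0H$.

\subsection{Replacing \texorpdfstring{$f$ by $g$}{f by g}}

\begin{lemma}\label{lemma.path}
There are a compact neighborhood $N$ of $B_0\cup\Delta$ with smooth boundary, an open set $U$ with $B_0\subset U\subset N$, and a path of functions $(f_s)_{0\leq s\leq1}$ defined near $N$, such that:
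\begin{enumerate}
\item $f_0=f$, $f_1=g$, and $f_s=f$ on $U$ for all $s$;
\item no $f_s$ has a critical point in $N\setminus U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with the linear path, and consider the section $(x,s)\mapsto df_s(x)$ of $T^*\hV$ over $\Delta\times[0,1]$. It does not vanish for $s$ near $0$ or $1$, or for $x$ near $B_0$. Choose finitely many functions of $(x,s)$, supported away from these places, whose $x$-differentials span $T^*_x\hV$ at each zero of the section. The bundle has rank 4, and $\Delta\times[0,1]$ has dimension 3. By Sard's theorem, adding a generic small linear combination of these functions to $f_s$ removes all the zeros. Now take $N$ and $U$ small enough.
\end{proof}

Let
\[
R=\{(x,\,s\,dg(x))\ :\ x\in\Delta,\ 0\leq s\leq3\}\subset T^*\hV.
\]
This is a compact set of dimension 3.

\begin{lemma}\label{lemma.rest}
A compactly supported Hamiltonian isotopy carries $\Gamma_f$ to a Lagrangian of the form $\Gamma_g|_N\cup Q$, where $Q$ is a closed set disjoint from $O$, from $T^*\hV|_{B_0}$, and from $R$.
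\end{lemma}

\begin{proof}
The Hamiltonian $-\del_sf_s$ generates fiberwise translations which take $\Gamma_{f}$ to $\Gamma_{f_s}$. It vanishes over $U$. The compact set
\[
\{(x,df_s(x))\ :\ x\in N\setminus U,\ 0\leq s\leq1\}
\]
misses $O$ by Lemma~\ref{lemma.path}. Multiply the Hamiltonian by a compactly supported cutoff function which equals $1$ near this set and vanishes near $O$. The resulting time-one map $\phi$ fixes $O$ and $T^*U$ pointwise, and takes $\Gamma_f|_N$ to $\Gamma_g|_N$. Put
\[
Q=\phi\big(\Gamma_f|_{\hV\setminus\interior N}\big).
\]
Then $Q$ is closed and misses both $O$ and $T^*U$. It meets $\Gamma_g|_N$ only over $\del N$.

Since $\Delta\subset\interior N$, the compact set $Q\cap R$ is disjoint from the closed set
\begin{equation}\label{eqn.closed}
O\ \cup\ T^*\hV|_{B_0}\ \cup\ \Gamma_g|_N.
\end{equation}
Choose finitely many Hamiltonians, compactly supported in the complement of (\ref{eqn.closed}), whose vector fields span the tangent space of $T^*\hV$ at each point of $Q\cap R$. We have $\dim Q+\dim R=7<8$. So by Sard's theorem, the time-one map of a generic small linear combination of them moves $Q$ off $R$. This map fixes (\ref{eqn.closed}) pointwise, so the other properties persist.
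\end{proof}

Since $R$ is compact and $Q$ is closed, there are a number $\rho>0$ and an open neighborhood $N'\subset\interior N$ of $\Delta$ such that $Q$ is disjoint from
\[
\cU=T^*\hV|_{B_0}\ \cup\ \big\{(x,p)\ :\ x\in N',\ \dist\big(p,\,[0,3]\cdot dg(x)\big)\leq\rho\big\}.
\]
The set $\cU$ is fiberwise convex, and it contains the part of $\Gamma_g$ over $B_0\cup N'$.

\subsection{Cancelling the critical points}

\begin{lemma}\label{lemma.cancel}
There is a function $g_2$ on $N$ without critical points, such that $g_2-g$ has compact support in $B_0\cup N'$, and such that $\Gamma_{g_2}$ lies in $\cU$ over this support.
\end{lemma}

\begin{proof}
Choose a gradient-like vector field $\xi$ for $g$ on $B$ which is tangent to the intervals of $H\times[-1,1]$. Its flow extends this product structure to a collar of $\del_0H\times[-1,1]$ in $B_0$. We will use two cutoff functions $\beta,\beta':B\to[0,1]$, both constant along the flow lines of $\xi$.

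The function $\beta$ equals $1$ on the part of $B_0$ outside the collar, and vanishes near $H\times[-1,1]$.

For $\beta'$, let $H'\subset H\cap N'$ be the image of an embedding of $H$ which is the identity near $\del_0H$, and put
\[
B'=B_0\cup\big(H'\times[-1,1]\big).
\]
We may assume that $H'$ misses $\del_1H$. The pair $(B',g)$ is diffeomorphic to $(B,g)$, so we may regard $g^0$ as a function on $B'$. Let $\beta'$ equal $1$ on $B'$ and vanish outside $B_0\cup(H''\times[-1,1])$, where $H''$ is a compact subset of $H\cap N'$ missing $\del_1H$. Now choose $0<\delta<1/2$ so that
\begin{equation}\label{eqn.delta}
H''\times[-\delta,\delta]\subset N'
\qquad\text{and}\qquad
2\delta\max|d\beta'|\leq\rho.
\end{equation}

{\bf Squeezing the critical values.} Let $\lambda$ be an increasing diffeomorphism of $[-1,1]$ which is the identity near the endpoints and satisfies $|\lambda(\pm1/2)|<\delta/2$. Put
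\[
g_1=g+\beta\cdot(\lambda\circ g-g).
\]
Then $\xi g_1=(1-\beta+\beta\lambda'(g))\,\xi g$. So $g_1$ has the same critical points as $g$, and its critical values lie in $(-\delta/2,\delta/2)$. It equals $g$ outside a compact subset of $\interior B_0$.

{\bf A thin copy of the model.} Let $B''=B'\cap\{|g_1|\leq\delta/2\}$. Choose an increasing diffeomorphism $\mu:[-1,1]\to[-\delta/2,\delta/2]$ which is the identity on an open interval containing the critical values of $g_1$. Sliding along the flow lines of $\xi$ gives a diffeomorphism $\Theta:B'\to B''$ with $g_1\circ\Theta=\mu\circ g_1$. Near $\del B'$ we have $g^0=g=g_1$. Therefore
\[
\tilde g=\mu\circ g^0\circ\Theta^{-1}:B''\to\RR
\]
has no critical points, and equals $g_1$ near $\del B''$.

{\bf Flattening and cancelling.} For small $\epsilon>0$, choose a diffeomorphism $\kappa$ of $\RR$ such that
\[
\kappa(y)=\epsilon y\ \text{ for }|y|\leq\delta/2,
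\qquad
\kappa(y)=y\ \text{ for }|y|\geq\delta,
\qquad
0<\kappa'\leq3.
\]
Define
\[
g_2=
\begin{cases}
\epsilon\,\tilde g&\text{on }B'',\\
g_1+\beta'\cdot(\kappa\circ g_1-g_1)&\text{on }B\setminus B''.
\end{cases}
\]
The second formula defines a smooth function on all of $B$, equal to $\epsilon g_1$ on $B''$. The first formula also equals $\epsilon g_1$ near $\del B''$. So $g_2$ is smooth. It has no critical points on $B''$. It has none on $B\setminus B''$ either, since there
\[
\xi g_2=\big(1-\beta'+\beta'\kappa'(g_1)\big)\,\xi g_1>0.
\]
The difference $g_2-g$ is supported in $B_0\cup(H''\times[-\delta,\delta])$ and vanishes near $\del B$. So $g_2$ extends by $g$ to a function on $N$ without critical points.

It remains to check that $\Gamma_{g_2}$ lies in $\cU$. Over $B_0$ there is nothing to check. Over $B''$ we have $|dg_2|=\epsilon|d\tilde g|\leq\rho$ once $\epsilon$ is small, because $\tilde g$ does not depend on $\epsilon$. On the rest of $H''\times[-\delta,\delta]$ we have $g_1=g$, and
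\[
dg_2=\big(1-\beta'+\beta'\kappa'(g)\big)\,dg+\big(\kappa(g)-g\big)\,d\beta'.
\]
The coefficient of $dg$ lies in $[0,3]$. The last term has norm at most $\rho$ by (\ref{eqn.delta}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.disjunction}]
By Lemma~\ref{lemma.rest}, it suffices to move $\Gamma_g|_N\cup Q$ off $O$. Over the support of $g_2-g$, the graphs $\Gamma_{g+s(g_2-g)}$ for $0\leq s\leq1$ sweep out a compact set. It lies in $\cU$ by fiberwise convexity, so it misses $Q$. Multiply the Hamiltonian $g-g_2$ by a compactly supported cutoff function which equals $1$ near this set and vanishes near $Q$. The resulting flow carries $\Gamma_g|_N\cup Q$ to $\Gamma_{g_2}|_N\cup Q$, which is disjoint from $O$.
\end{proof}

\section{Appendix: The trivial model}

\subsection{Proof of Lemma~\ref{lemma.model}}

Let $Y=f^{-1}(0)\cong\#^m(S^1\times S^2)$, with the spin structure induced from $V$. Choose a gradient-like vector field for $f$ which realizes the AC handle decomposition. The descending disks of the index 3 points meet $Y$ in the belt spheres $S_1,\ldots,S_m$ of the 1-handles of $C$. The ascending disks of the index 2 points meet $Y$ in the attaching link $K=K_1\cup\dots\cup K_m$ of the 2-handles of $C$. We may assume that $K$ is transverse to $S=\bigcup S_i$. Note that $Y\setminus S$ is a punctured 3-sphere, hence connected.

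{\bf A standard link with the same words.} The intersections of $K_j$ with $S$ spell a cyclic word, which represents the conjugacy class of $x_j$. So this word is obtained from the one-letter word $x_j$ by repeatedly inserting pairs $x_i^{\pm1}x_i^{\mp1}$.

Let $K^0$ be a link whose $j$th component crosses $S_j$ once and misses the other spheres. Since $Y\setminus S$ is connected, each insertion can be realized by an isotopy which pushes a small arc of the link through $S_i$ from the appropriate side. Hence $K^0$ is isotopic to a link $K'$ which spells the same cyclic words as $K$.

The words give a bijection between $K'\cap S$ and $K\cap S$. Any bijection between finite subsets of a 2-sphere is realized by an isotopy. So we may assume that $K'=K$ in a closed product neighborhood $\nu$ of $S$, compatibly with this bijection. Outside $\nu$, each arc of $K$ then has the same endpoints as the corresponding arc of $K'$.

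Let $Y_0\subset Y$ be the union of $\nu$ with thin tubes around the arcs of $K$. There is an orientation-preserving embedding
\[
e:Y_0\to Y
\]
which is the identity on $\nu$ and takes $K$ to $K'$. We choose it to preserve the spin structure. This is possible because, on each tube, the obstruction to extending the identity isomorphism of spin structures from $\nu$ lies in $\pi_1SO(3)=\ZZ/2$, and changes when we give the tube a full twist.

{\bf The manifold $B_0$.} Each flow line through $Y\setminus(S\cup K)$ runs from $f=-1$ to $f=1$. Let $B_0$ be the complement in $V$ of the flow lines through $Y\setminus Y_0$. Up to smoothing corners, $B_0$ is obtained from $Y_0\times I$, for an interval $I$, by attaching 3-handles along $S$ on the top and 2-handles along $K$ on the bottom.

We claim that $B_0$ is a 1-handlebody, possibly disconnected. Each component of $\nu\times I$, together with its 3-handle, is a 4-ball. Each tube, multiplied by $I$, is a 1-handle attached to these balls. The circle $K_j$ has at least one arc. It runs exactly once over the 1-handle of that arc, and no other $K_i$ meets this 1-handle. So each 2-handle cancels a 1-handle, which proves the claim.

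{\bf A product cobordism containing $B_0$.} Define
\[
V'=B_0\ \cup\ \Big(\big(Y\setminus\interior e(Y_0)\big)\times[-1,1]\Big),
\]
glued along $\del Y_0\times[-1,1]$ using $e$. Let $g:V'\to[-1,1]$ equal $f$ on $B_0$, and equal the second coordinate on the other piece. We attach collars to $V'$ and extend $e$ slightly. Then neighborhoods of $B_0$ in $\hV$ and in the collared $V'$ are identified, matching $f$ with $g$.

The top boundary of $V'$ is $S^3$. Its middle level is $Y$, with descending spheres $S$ and ascending circles $K'$. Since $K'$ is isotopic to $K^0$, the critical points of $g$ cancel in pairs, whatever the framings are \cite[Theorem~5.4]{milnor}. So there is a function $g^0:V'\to[-1,1]$ without critical points which equals $g$ near $\del V'$. In particular $V'\cong S^3\times[-1,1]$.

Because $e$ preserves the spin structure, the spin structure that $B_0$ inherits from $V$ glues to the product spin structure on the other piece of $V'$. So $V$ and $V'$ induce isomorphic spin structures on $B_0$.

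{\bf Embedding $V'$ in $\hV$.} Embed the collared $V'$ in a coordinate ball of $\hV$, preserving orientation. We now have two orientation-preserving embeddings into $\hV$ of a closed regular neighborhood of $B_0$: the inclusion, and the one through $V'$. Since $V'$ has only one spin structure, they induce isomorphic spin structures.

These two embeddings are ambiently isotopic. To see this, present each component of the 1-handlebody with a single 0-handle. By the disk theorem, we can make the embeddings agree on the 0-handles. The cores of the 1-handles are then arcs with common endpoints in a simply connected 4-manifold, so we can make them agree too. The two normal framings of each core differ by an element of $\pi_1SO(3)$. This element is trivial, since otherwise the two spin structures would differ on the loop through that 1-handle. Uniqueness of tubular neighborhoods finishes the isotopy.

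So we may regard $V'$ as a submanifold of $\hV$, by an embedding which is the identity near $B_0$.

{\bf Removing a tube.} Pick $y\in Y\setminus e(Y_0)$, and let $\ell=\{y\}\times[-1,1]\subset V'$. We arrange that $g^0=g$ near $\ell$.

The function $g^0$ is the projection for some product structure on $V'$. So there is an arc $\ell^0$, parametrized by $g^0$, which agrees with $\ell$ near its ends. Since $V'$ is a simply connected 4-manifold, the parametrized arcs $\ell$ and $\ell^0$ are ambiently isotopic relative to a neighborhood of $\del V'$. After composing $g^0$ with a diffeomorphism, we therefore have $g^0=g$ along $\ell$. Both functions then have positive derivative along every interval $\{y'\}\times[-1,1]$ with $y'$ near $y$. So interpolating between them with a cutoff function of $y'$ creates no critical points, and makes them agree near $\ell$.

Finally, let $D$ be a closed ball around $y$, so small that $g^0=g$ near $D\times[-1,1]$. Set
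\[
H=Y\setminus\interior\big(e(Y_0)\cup D\big),
\qquad
B=B_0\cup\big(H\times[-1,1]\big),
\]
with $\del_0H=e(\del Y_0)$ and $\del_1H=\del D$. The manifold $H$ is obtained from a punctured 3-sphere by removing a ball and tubes around arcs, so it is connected. The other assertions of Lemma~\ref{lemma.model} hold by construction. \qed

\begin{thebibliography}{CFHS96}

\bibitem[Abo12a]{abouzaid-spheres}
M. Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. \textbf{175} (2012), 71--185.

\bibitem[Abo12b]{abouzaid-nearby}
M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. \textbf{189} (2012), 251--313.

\bibitem[AACK25]{aack}
M. Abouzaid, D. \'Alvarez-Gavela, S. Courte, and T. Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

\bibitem[AK18]{abouzaid-kragh}
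M. Abouzaid and T. Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. \textbf{220} (2018), 207--237.

\bibitem[BS19]{barraud-suarez}
J.-F. Barraud and L. S. Su\'arez, \emph{The fundamental group of a rigid Lagrangian cobordism}, Ann. Math. Qu\'e. \textbf{43} (2019).

\bibitem[BC14]{biran-cornea}
P. Biran and O. Cornea, \emph{Lagrangian cobordism and Fukaya categories}, Geom. Funct. Anal. \textbf{24} (2014), 1731--1830.

\bibitem[Cer68]{cerf}
J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[CE17]{courte-ekholm}
S. Courte and T. Ekholm, \emph{Lagrangian fillings and complicated Legendrian unknots}, arXiv preprint, 2017.

\bibitem[CFHS96]{cfhs}
C. L. Curtis, M. H. Freedman, W. C. Hsiang, and R. Stong, \emph{A decomposition theorem for h-cobordant smooth simply-connected compact 4-manifolds}, Invent. Math. \textbf{123} (1996), 343--348.

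\bibitem[DR16]{rizell}
G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. \textbf{14} (2016), 811--901.

\bibitem[EKS15]{eks}
T. Ekholm, T. Kragh, and I. Smith, \emph{Lagrangian exotic spheres}, arXiv:1503.00473.

\bibitem[EG97]{eliashberg-gromov}
Y. Eliashberg and M. Gromov, \emph{Lagrangian intersections and the stable Morse theory}, Boll. Un. Mat. Ital. B (7) \textbf{11} (1997), suppl.

\bibitem[EM02]{eliashberg-mishachev}
Y. Eliashberg and N. Mishachev, \emph{Introduction to the h-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[FS98]{fintushel-stern}
R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

\bibitem[Fre82]{freedman}
M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[Gro86]{gromov}
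M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hau20]{haug}
L. Haug, \emph{Lagrangian antisurgery}, Math. Res. Lett. \textbf{27} (2020).

\bibitem[Kna12]{knapp}
A. Knapp, \emph{Symplectic structures on the cotangent bundles of open 4-manifolds}, arXiv:1209.3045.

\bibitem[Kra13]{kragh}
T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M. Abouzaid, Geom. Topol. \textbf{17} (2013), 639--731.

\bibitem[Lau95]{laudenbach}
F. Laudenbach, \emph{Engouffrement symplectique et intersections lagrangiennes}, Comment. Math. Helv. \textbf{70} (1995), 558--614.

\bibitem[Lee76]{lees}
J. A. Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. \textbf{43} (1976), 217--224.

\bibitem[Mat96]{matveyev}
R. Matveyev, \emph{A decomposition of smooth simply-connected h-cobordant 4-manifolds}, J. Differential Geom. \textbf{44} (1996), 571--582.

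\bibitem[Maz61]{mazur}
B. Mazur, \emph{A note on some contractible 4-manifolds}, Ann. of Math. \textbf{73} (1961), 221--228.

\bibitem[MS21]{melvin-schwartz}
P. Melvin and H. Schwartz, \emph{Higher order corks}, Invent. Math. \textbf{224} (2021); arXiv:1902.02840.

\bibitem[Mil65]{milnor}
J. Milnor, \emph{Lectures on the h-cobordism theorem}, Princeton Univ. Press, 1965.

\bibitem[Ope26]{openai}
OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Su\'a17]{suarez}
L. S. Su\'arez, \emph{Exact Lagrangian cobordism and pseudo-isotopy}, Internat. J. Math. \textbf{28} (2017); arXiv:1412.0697.

\bibitem[Tan14]{tanaka-h}
H. L. Tanaka, \emph{In simply-connected cotangent bundles, exact Lagrangian cobordisms are h-cobordisms}, arXiv preprint, 2014.

\bibitem[Tan16]{tanaka}
H. L. Tanaka, \emph{The Fukaya category pairs with Lagrangian cobordisms}, arXiv:1607.04976.

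\bibitem[Wei91]{weinstein}
A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.

\end{thebibliography}

\end{document}
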